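\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\G}{\mathbf G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fT}{\mathfrak T}
\newcommand{\tu}{\tilde u}
\newcommand{\tw}{\tilde w}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Two-weight $L^2\to L^q$ bounds for the Hilbert transform]{Two-weight $L^2\to L^q$ bounds for the Hilbert transform in the case $0\le q<1$}
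\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Two-weight inequalities, Hilbert transform, Wolff potentials, Maurey--Nikishin factorization, model spaces}

\begin{abstract}
Let $\sigma,\omega$ be arbitrary finite measures on the unit circle, and let
$$H(f\sigma)(z):=\int\frac{f(\xi)}{1-\bar\xi z}\,d\sigma(\xi).$$
We construct an explicit Wolff-type potential that measures how much of $\omega$ must be discarded for $H(\,\cdot\,\sigma)$ to map $L^2(\sigma)$ into $L^2(\omega)$ with a prescribed norm. This gives necessary and sufficient conditions, free of auxiliary weights, for the $L^2(\sigma)\to L^{q,\infty}(\omega)$ inequality when $0<q<1$. Together with one quadratic testing condition, the potential also characterizes the $L^2(\sigma)\to L^q(\omega)$ inequality.

In the endpoint case $q=0$, we characterize the pairs of measures for which $H(f\sigma)$ has nontangential limits $\omega$-almost everywhere for every $f\in L^2(\sigma)$. This extends the Ahern--Clark theorem on model spaces from point masses to arbitrary measures.
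\end{abstract}
\maketitle
\tableofcontents

\section*{Notation}
\begin{tabular}{c l}
$\bD,\ \bT,\ m$ & The unit disc, the unit circle, and area measure.\\
$\delta(z)$ & The distance to the boundary, $\delta(z):=1-|z|$.\\
$k_z,\ P_z$ & The kernels $k_z(x):=\sqrt{1-|z|^2}/(1-\bar zx)$ and $P_z(x):=|k_z(x)|^2$.\\
$P\mu$ & The Poisson integral, $P\mu(z):=\int P_z\,d\mu$.\\
$u,\ w$ & The Poisson integrals $u:=P\sigma$ and $w:=P\omega$.\\
$\tu,\ \tw$ & Their harmonic conjugates, vanishing at the origin.\\
$h$ & The Herglotz integral, $h:=u+i\tu=2H\sigma-\sigma(\bT)$.\\
$A,\ \rho$ & The functions $A:=\sqrt{uw}$ and $\rho:=u/w$.\\
$U$ & The radial maximal function, $U(x):=\sup_{0\le t<1}A(tx)$.\\
$\omega_\lambda$ & The restriction of $\omega$ to the closed set $\{U\le\lambda\}$.\\
$g(z,z')$ & The Green function of $-\frac12\Delta$, $g(z,z'):=\frac1\pi\log\big|\frac{1-\bar zz'}{z-z'}\big|$.\\
$\G\varphi$ & The Green potential, $\G\varphi(z):=\int_\bD g(z,\cdot)\,\varphi\,dm$.\\
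$r$ & The exponent given by $\frac1r=\frac1q-\frac12$.
\end{tabular}
\smallskip

The measures $\sigma,\omega$ are finite, positive, nonzero Borel measures on $\bT$. The value of an analytic function at a point of $\bT$ means its finite nontangential limit. Implicit constants and the constants $c,C$ depend at most on $q$.

\section{Introduction}
The Hilbert transform on the circle, in its Cauchy form, takes $f\in L^2(\sigma)$ to the boundary values of
$$H(f\sigma)(z):=\int_\bT\frac{f(\xi)}{1-\bar\xi z}\,d\sigma(\xi),\qquad z\in\bD.$$
We study the two-weight inequality
\begin{equation}\label{eq:main}
\norm{H(f\sigma)}_{L^q(\omega)}\le C\norm{f}_{L^2(\sigma)}
\end{equation}
and its weak-type version for $0<q<1$. We also study the endpoint $q=0$, which asks only that the boundary values exist $\omega$-almost everywhere.

For a trigonometric polynomial $f$, the function $H(f\sigma)-\frac12fh$ is a Laurent polynomial, so $H(f\sigma)$ has a boundary value wherever $h$ does. Operator norms are computed on such $f$, and are infinite unless $h$ has boundary values $\omega$-a.e. We shall see that the inequalities then extend to every $f\in L^2(\sigma)$.

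For $q=2$, inequality \eqref{eq:main} is characterized by testing the operator and its adjoint. This was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}, and for general measures by Hyt\"onen \cite{H}. Li, Shen, Volberg and Wick \cite{LSVW} recently extended the theorem to Riesz transforms. The $L^p\to L^p$ inequality, $1<p<\infty$, was characterized by Li, Sawyer, Shen and Wick \cite{LSSW} through the pair of quadratic testing conditions proposed in \cite{HVu}.

For $q<1$, there is no adjoint to test. The closest earlier results that we know of are these:
\begin{itemize}
\item For positive dyadic operators, Cascante, Ortega and Verbitsky \cite{COV} found a Wolff potential criterion under a restriction on the coefficients. H\"anninen and Verbitsky \cite{HV} treated general coefficients by Maurey's factorization. Their criterion involves an unknown auxiliary family, and they asked for explicit integral conditions instead.
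\item For singular $\sigma$, the case $q=0$ concerns the boundary behaviour of a model space. Ahern and Clark \cite{AC} solved it when $\omega$ is a point mass, and Poltoratski \cite{P} proved convergence almost everywhere with respect to Clark measures. Aleksandrov \cite{A} proved convergence $\omega$-a.e.\ whenever the functions in the model space can be defined $\omega$-a.e.\ in a natural weak sense.
\end{itemize}

Factorization applies to the Hilbert transform too. It says that \eqref{eq:main} holds if and only if the $L^2$ testing conditions hold for $\sigma$ and $\phi\omega$ with some suitable weight $\phi$. Since the dual condition depends on cancellation, it is not monotone in $\phi$, and it is unclear how to decide whether such a weight exists. We remove the unknown weight by means of the following potential.

\begin{definition}[Wolff potential of the Hilbert transform]\label{def:W}
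For $\lambda>0$, set
$$\beta_\lambda:=\G\big(1_{\{A<2\lambda\}}\nabla\tu\cdot\nabla w\big),\qquad M_\lambda:=\tw-\frac{\beta_\lambda}{u},\qquad N_\lambda:=\tu+\frac{\beta_\lambda}{w}.$$
For $z\in\bD$, let $E_\lambda(z)$ be the set of those $x\in\{U\le\lambda\}$ at which $h(x)$ exists and
$$\int\min\big(|h-h(z)|,\,|h(x)-h(z)|\big)^2P_z\,d\omega_\lambda>\lambda^2u(z).$$
With the density
\begin{equation}\label{eq:v}
v_\lambda(z,x):=\frac{1_{\{A\ge\lambda/2\}}}{\delta^2}+\frac{1_{\{A<\lambda\}}}{\lambda^2}\Big(\rho|\nabla M_\lambda|^2+1_{E_\lambda(z)}(x)\,\rho^{-1}|\nabla N_\lambda|^2\Big),
\end{equation}
we define
$$W_\lambda(x):=\int_\bD v_\lambda(z,x)P_z(x)g(0,z)\,dm(z),\qquad \kappa(\lambda):=\int\min(W_\lambda,1)\,d\omega.$$
\end{definition}

The definition makes sense for every pair of measures: by Section \ref{sec:pot}, the integral $\beta_\lambda$ converges absolutely and $h$ has boundary values $\omega_\lambda$-a.e.

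\begin{remark}
The three terms of \eqref{eq:v} resemble the three series in Kolmogorov's theorem. The first detects large values of the Poisson $A_2$ product, the second controls a truncated drift, and the third a truncated variance.

The second term explains the name. If the measures have smooth positive densities and $A<\lambda$, then $M_\lambda=P(\tw\sigma)/P\sigma$. The $\omega$-integral of that part of $W_\lambda$ is then the energy $\lambda^{-2}\inf_c\int|\tw-c|^2d\sigma$, as in Wolff's inequality.
\end{remark}

Let $\fT$ be the least constant in the quadratic testing condition
\begin{equation}\label{eq:Q}
\Big\|\Big(\sum_ia_i|H(k_{z_i}\sigma)|^2\Big)^{1/2}\Big\|_{L^q(\omega)}\le\fT\Big(\sum_ia_iu(z_i)\Big)^{1/2},
\end{equation}
taken over finite families of points $z_i\in\bD$ and numbers $a_i\ge0$.

\begin{theorem}[Characterization of the norm inequalities]\label{thm:norm}
Let $0<q<1$. Then:
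\begin{enumerate}[label=(\roman*)]
\item (Weak type) $\displaystyle\norm{H(\,\cdot\,\sigma)}_{L^2(\sigma)\to L^{q,\infty}(\omega)}\approx\sup_{\lambda>0}\lambda\,\kappa(\lambda)^{1/r}$.
\item (Strong type) $\displaystyle\norm{H(\,\cdot\,\sigma)}_{L^2(\sigma)\to L^{q}(\omega)}\approx\fT+\Big(\int_0^\infty\kappa(\lambda)\lambda^{r-1}d\lambda\Big)^{1/r}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Characterization of almost everywhere convergence]\label{thm:ae}
The following assertions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item For every $f\in L^2(\sigma)$, the function $H(f\sigma)$ has finite nontangential limits $\omega$-almost everywhere.
\item $W_\lambda\to0$ in $\omega$-measure as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

Both theorems rest on one quantitative statement. Call a Borel set $G\subseteq\bT$ \emph{$\lambda$-good} if $\norm{H(\,\cdot\,\sigma)}_{L^2(\sigma)\to L^2(\omega|_G)}\le\lambda$, and let
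$$\fn(\lambda):=\inf\{\omega(\bT\setminus G): G\text{ is $\lambda$-good}\}.$$

\begin{theorem}[Size of the good sets]\label{thm:piece}
For every $\lambda>0$, with absolute constants:
\begin{enumerate}[label=(\roman*)]
\item (Sufficiency) $\fn(C\lambda)\lesssim\kappa(\lambda)$.
\item (Necessity) $\displaystyle\kappa(\lambda)\lesssim\Big(\frac1\lambda\int_0^\lambda\sqrt{\fn(t)}\,dt\Big)^2$.
\end{enumerate}
\end{theorem}

For a single measure, boundedness on a big piece is the subject of the $Tb$ theorem of Nazarov, Treil and Volberg \cite{NTVb}. Theorem \ref{thm:piece} is a two-weight statement of that kind, with a converse.

Next, let $\Theta$ be an inner function with $\Theta(0)=0$, and let $K_\Theta:=H^2\ominus\Theta H^2$. For $\alpha\in\bT$, the Clark measure $\sigma_\alpha$ is defined by $P\sigma_\alpha=\operatorname{Re}\frac{\alpha+\Theta}{\alpha-\Theta}$.

\begin{corollary}[Ahern--Clark theorem for arbitrary measures]\label{cor:model}
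Choose $\alpha$ so that $\Theta$ has the boundary value $\alpha$ only on an $\omega$-null set; this excludes at most countably many $\alpha$. Then every function in $K_\Theta$ has finite nontangential limits $\omega$-a.e.\ if and only if the potentials $W_\lambda$ of the pair $(\sigma_\alpha,\omega)$ tend to zero in $\omega$-measure.
\end{corollary}

When $\omega$ is a point mass at $x$, the condition of Ahern and Clark reads $\int|\xi-x|^{-2}d\sigma_\alpha(\xi)<\infty$, which is the same as $U(x)<\infty$.

The proofs compare Brownian motion conditioned by $\sigma$ with Brownian motion conditioned by $\omega$. They do not invoke the $L^2$ theorem, whose reproducing kernel form is the unstopped case of Proposition \ref{prop:T1}. The use of Maurey's theorem follows \cite{HV}. Testing on reproducing kernels and its relation to $K_\Theta$ were studied in \cite{NV}. Lemma \ref{lem:bellman} is a Bellman function argument in the manner of \cite{NTV,PW}, and Lemma \ref{lem:conc} is related to the quasi-additivity of Green energy \cite{AE}.

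Section \ref{sec:prelim} collects the standard tools, and Section \ref{sec:pot} establishes the basic properties of the potential. Section \ref{sec:T1} proves a two-weight inequality up to a stopping time. Theorem \ref{thm:piece} is proved in Section \ref{sec:piece}, and the other results in Section \ref{sec:norm}.

Our results are confined to the domain $L^2(\sigma)$, and the strong-type criterion retains condition \eqref{eq:Q}, which is an $\ell^1\to L^{q/2}$ inequality for a positive kernel. This leaves two questions.

\begin{problem}
Is there an explicit potential for the domain $L^p(\sigma)$, $p\ne2$?
\end{problem}

\begin{problem}
Can $\fT$ be replaced by an explicit integral in Theorem \ref{thm:norm}(ii)?
\end{problem}

\section{Preliminaries}\label{sec:prelim}
Replacing $\omega$ by $\lambda^{-2}\omega$ turns $W_\lambda$ into $W_1$ and $\lambda$-good sets into $1$-good sets. We use this to normalize $\lambda=1$, and then drop the subscript from $\beta,M,N,E$.

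\subsection{Maurey--Nikishin factorization}
We use Maurey's theorem (\cite[Theorem 2]{M}; see \cite[Section 2.1]{HV}) in the following form.

\begin{theorem}[Maurey]\label{thm:maurey}
Let $0<q<2$. Suppose that a family $\{g_i\}$ of measurable functions satisfies $\norm{(\sum a_i|g_i|^2)^{1/2}}_{L^q(\omega)}\le(\sum a_i)^{1/2}$ for all finitely supported $a_i\ge0$. Then there is a bounded function $\phi>0$ with $\int\phi^{-r/2}d\omega\le2$ and $\int|g_i|^2\phi\,d\omega\le1$ for every $i$.
\end{theorem}

Here $\phi=(\Psi+1/\omega(\bT))^{-2/r}$, where $\Psi$ is Maurey's density for the family $\{|g_i|^2\}$ and the exponent $q/2$.

\begin{lemma}\label{lem:fact}
Let $0<q<1$, and write $H$ for the boundary value operator.
\begin{enumerate}[label=(\roman*)]
\item $\int_0^\infty\fn(\lambda)\lambda^{r-1}d\lambda\lesssim\norm{H}^r_{L^2(\sigma)\to L^q(\omega)}$.
\item $\sup_\lambda\lambda^r\fn(\lambda)\approx\norm{H}^r_{L^2(\sigma)\to L^{q,\infty}(\omega)}$.
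\item If $H:L^2(\sigma)\to L^0(\omega)$ is continuous, then $\fn(\lambda)\to0$ as $\lambda\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let the norm be $1$. By Khintchine's inequality, Theorem \ref{thm:maurey} applies to the functions $cH(f\sigma)/\norm{f}_{L^2(\sigma)}$. The sets $\{\phi\ge\lambda^{-2}\}$ are then $C\lambda$-good.

(ii) If $\norm{f}_{L^2(\sigma)}=1$, then $\omega(|H(f\sigma)|>t)\le\fn(\lambda)+\lambda^2/t^2$. Optimizing in $\lambda$ gives one inequality.

Conversely, let the weak norm be $1$, and let $\omega(S)\le t$. Kolmogorov's inequality gives $\norm{1_SH}_{L^2\to L^{q/2}}\lesssim t^{1/q}$. By (i), applied to $\omega|_S$ and $q/2$, there is a $Ct^{-1/r}$-good set $G\subseteq S$ with $\omega(S\setminus G)\le t/2$. Iterate this from $S=\bT$. The norms form a geometric series, so $\fn(Ct^{-1/r})\le t$ for all $t>0$.

(iii) By Nikishin's theorem \cite[Chapter VI]{GR}, a continuous linear map from $L^2$ to $L^0(\omega)$ is of weak type $(2,2)$ outside a set of arbitrarily small measure. Apply (i) outside that set.
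\end{proof}

\subsection{Testing on reproducing kernels}
\begin{lemma}\label{lem:RK}
Let $\nu$ be a finite measure such that $h$ has boundary values $\nu$-a.e., and let $\tw_\nu$ be the conjugate of $P\nu$.
\begin{enumerate}[label=(\roman*)]
\item If $\norm{H(k_z\sigma)}^2_{L^2(\nu)}\le\lambda^2u(z)$, then
$$u(z)P\nu(z)\le4\lambda^2\quad\text{and}\quad\int|h-h(z)|^2P_z\,d\nu\le4\lambda^2u(z).$$
\item If $\norm{H(\,\cdot\,\sigma)}_{L^2(\sigma)\to L^2(\nu)}\le\lambda$, then {\rm(i)} applies to every $z$. Moreover, there is $\psi\in L^2(\sigma)$ such that $\int|\psi-\tw_\nu(z)|^2P_z\,d\sigma\le4\lambda^2P\nu(z)$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2H(k_z\sigma)=k_z\,(h+\overline{h(z)})$. Since $\operatorname{Re}h\ge0$, the modulus $|h+\overline{h(z)}|$ dominates both $u(z)$ and $|h-h(z)|$. This proves (i).

For (ii), let $T:L^2(\sigma)\to L^2(\nu)$ be the bounded extension. Polynomial approximation gives $Tk_z=H(k_z\sigma)$, and $\norm{k_z}^2_{L^2(\sigma)}=u(z)$. Let $S$ denote multiplication by the variable. Then $(T-STS^*)f=\int f\,d\sigma$, and hence $(T^*-ST^*S^*)f=\int f\,d\nu$. Applying $T^*$ to the constant function $(1-\bar zS)k_z$, we obtain
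$$T^*k_z=k_z\Big(T^*1+\int\frac{\bar z\xi}{1-\bar z\xi}\,d\nu(\xi)\Big).$$
The last integral has imaginary part $-\frac12\tw_\nu(z)$, so we may take $\psi:=2\operatorname{Im}T^*1$.
\end{proof}

\subsection{Conditioned Brownian motion}
We refer to \cite{D,RY} for the facts in this subsection. Let $B$ be planar Brownian motion started at $0$ and killed at its exit time $\zeta$ from $\bD$. Its law is $\bP$, its filtration is $(\cF_t)$, and its exit point is $X$.

For a function $\varphi$ on $\bD$, we write $\varphi_t:=\varphi(B_t)$. The first time at which something happens is understood to be $\zeta$ if it never happens. Let $\zeta_n$ be the exit time from $\{|z|<1-1/n\}$. A stopping time is \emph{interior} if it is at most some $\zeta_n$.

Let $\bP^x$ be the law of $B$ conditioned to exit at $x$, and let $\bP^\mu:=\int\bP^xd\mu(x)$, a measure of mass $\mu(\bT)$. For a stopping time $t$ and an $\cF_t$-measurable $Y\ge0$,
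\begin{equation}\label{eq:doob}
\E^\mu[Y;\,t<\zeta]=\E[Y\,(P\mu)_t;\,t<\zeta].
\end{equation}
On $\{t<\zeta\}$, we have
\begin{equation}\label{eq:cond}
\E^\mu[f(X)\,|\,\cF_t]=\Big(\frac{P(f\mu)}{P\mu}\Big)_t,\qquad \E^\mu\Big[\int_t^\zeta\varphi_s\,ds\,\Big|\,\cF_t\Big]=\Big(\frac{\G(\varphi P\mu)}{P\mu}\Big)_t.
\end{equation}
Up to an interior time, all these measures are equivalent and their martingales are continuous. Up to such a time, a harmonic function divided by $P\mu$ is a bounded $\bP^\mu$-martingale, and $d\bP^\sigma=\rho_t\,d\bP^\omega$ on $\cF_t$. We write
$$a:=\nabla u/u,\qquad b:=\nabla w/w.$$
Under $\bP^\omega$, we have $dB=d\hat B+b\,dt$, where $\hat B$ is a Brownian motion.

Let $V$ be a continuous, adapted, increasing process, and let $s\le t$ be interior stopping times. Integration by parts gives
\begin{equation}\label{eq:transfer}
\E^\omega\Big[\int_s^t\rho\,dV\,\Big|\,\cF_s\Big]=\rho_s\,\E^\sigma[V_t-V_s\,|\,\cF_s].
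\end{equation}
It also gives the Carleson embedding: if $\E^\omega[V_t-V_s\,|\,\cF_s]\le\rho_s$ for all stopping times $s\le t$, then every continuous, adapted, increasing process $D\ge0$ satisfies
\begin{equation}\label{eq:carleson}
\E^\omega\int_0^tD\,dV\le\E^\sigma D_t.
\end{equation}
Finally, if $\cG$ is an event and $\tau$ is the first time that $\bP^\omega(\cG\,|\,\cF_t)\le\frac12$, then
\begin{equation}\label{eq:half}
\bP^\omega(\tau<\zeta)\le2\,\bP^\omega(\cG^c).
\end{equation}

\section{Basic properties of the potential}\label{sec:pot}
Let $\theta_\lambda$ be the first time that $A(B_t)\ge\lambda$.

\subsection{Green potential estimates}
\begin{lemma}\label{lem:bellman}
We have
\begin{equation}\label{eq:bellman}
\G\big(1_{\{A\le\lambda\}}A^2(|a|^2+|b|^2)\big)\le16\lambda A.
\end{equation}
The functions $uM_\lambda$ and $wN_\lambda$ are harmonic in $\{A<2\lambda\}$, and
\begin{equation}\label{eq:MN}
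|M_\lambda-\tw|\lesssim\lambda\rho^{-1/2},\qquad|N_\lambda-\tu|\lesssim\lambda\rho^{1/2},\qquad v_\lambda\lesssim\delta^{-2}.
\end{equation}
Moreover, every interior stopping time $t$ satisfies
\begin{equation}\label{eq:beta}
\norm{(\beta_\lambda/u)_t}_{L^2(\bP^\sigma)}\lesssim\int_0^\lambda\bP^\omega(\theta_\ell<\zeta)^{1/2}\,d\ell.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=1$. We have $\nabla A=\frac12A(a+b)$ and $\Delta A=-\frac14A|a-b|^2$. Hence
$$-\Delta\log(1+A)=\frac{A|a-b|^2}{4(1+A)}+\frac{A^2|a+b|^2}{4(1+A)^2}\ge\frac18\,1_{\{A\le1\}}A^2(|a|^2+|b|^2).$$
The Riesz decomposition of the positive superharmonic function $\log(1+A)\le A$ gives \eqref{eq:bellman}.

Put $j:=\nabla\tu\cdot\nabla w$. Since $|j|\le A^2|a||b|$, we get $|\beta|\lesssim A$, which gives the first two estimates in \eqref{eq:MN}. Harmonicity follows from $\frac12\Delta(w\tu)=j=-\frac12\Delta(u\tw)$.

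Next, let $A(z)<1$. By Harnack's inequality, on a disc of radius $c\delta(z)$ about $z$ we have $A<2$, and $u,w$ are comparable to their values at $z$. The harmonic functions $u(M-\tw(z))$ and $w(N-\tu(z))$ are $O(A(z))$ on this disc. The gradient estimate gives $u|\nabla M|+w|\nabla N|\lesssim A/\delta$ at $z$, and so $v_1\lesssim\delta^{-2}$.

Finally, let $\gamma:=\G(1_{\{\ell\le A<2\ell\}}|j|)$, so that $\gamma\lesssim\ell A$. Let $\theta$ be the first time at or after $t$ at which $A\ge\ell$. By the strong Markov property and the Cauchy--Schwarz inequality,
$$\gamma_t^2=\E[\gamma_\theta;\,\theta<\zeta\,|\,\cF_t]^2\lesssim\ell^2u_t\,\E[w_\theta;\,\theta<\zeta\,|\,\cF_t].$$
By \eqref{eq:doob}, $\E^\sigma(\gamma/u)_t^2=\E[\gamma_t^2/u_t]\lesssim\ell^2\,\bP^\omega(\theta_\ell<\zeta)$. Summing the norms over $\ell=1,\frac12,\frac14,\dots$ gives \eqref{eq:beta}.
\end{proof}

\subsection{Boundary values of the Herglotz integral}
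\begin{lemma}\label{lem:limit}
For every $\lambda>0$:
\begin{enumerate}[label=(\roman*)]
\item On $\{\theta_\lambda=\zeta\}$, $\bP^\omega$-almost surely, $h(X)$ exists and $h_t\to h(X)$ as $t\uparrow\zeta$.
\item The function $h$ has boundary values $\omega_\lambda$-a.e., and
$$\int|h-h(z)|P_z\,d\omega_\lambda\lesssim\lambda A(z)\qquad\text{for every }z\in\bD.$$
\end{enumerate}
\end{lemma}

In case (i), we write $h_\zeta:=h(X)$.

\begin{proof}
Start the $\omega$-conditioned process at $z$, normalize its law to be a probability, and stop it at $\theta_\lambda$. By \eqref{eq:cond} and \eqref{eq:bellman}, the variable $Y:=\int_0^{\theta_\lambda}u(|a|^2+|b|^2)\,dt$ has mean $O(\lambda\sqrt{\rho(z)})$.

The drift of $h_t$ has total variation at most $Y$. Since $u\le\lambda\sqrt\rho$ before $\theta_\lambda$, the quadratic variation of $h_t$ is at most $2\lambda Y\sup_t\sqrt{\rho_t}$. As $\rho_t$ is a positive supermartingale, $\sup_t\sqrt{\rho_t}$ has mean at most $2\sqrt{\rho(z)}$. By the Burkholder--Davis--Gundy inequality, $h_t$ converges as $t\uparrow\theta_\lambda$, and
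\begin{equation}\label{eq:L1}
\sup_{t<\theta_\lambda}|h_t-h(z)|\quad\text{has mean }O\big(\lambda\sqrt{\rho(z)}\big).
\end{equation}
By Lindel\"of's theorem for the bounded function $1/(1+h)$, a limit of $h$ along a curve ending at $X$ is also its nontangential limit there. This proves (i).

For (ii), assume that $\omega_\lambda\ne0$. Let $x$ be a point of $\{U\le\lambda\}$ nearest to $z$, and put $d:=|x-z|$ and $z':=(1-d/2)x$. Then $P_z\lesssim\frac{\delta(z)}{d}P_{z'}$ on $\{U\le\lambda\}$, and $P_z\lesssim\frac d{\delta(z)}P_{z'}$ on $\bT$. Hence
$$u(z)P\omega_\lambda(z)\lesssim A(z')^2\le\lambda^2.$$
Thus $\theta_{C\lambda}=\zeta$ for the pair $(\sigma,\omega_\lambda)$. Apply (i) and \eqref{eq:L1} to that pair.
\end{proof}

\subsection{The potential along a path}
\begin{lemma}\label{lem:conc}
Let $0\le\varphi\lesssim\delta^{-2}$ and $I:=\int_0^\zeta\varphi_t\,dt$. Then, for every $x\in\bT$,
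$$\min(\E^xI,1)\approx\E^x\min(I,1).$$
\end{lemma}

\begin{proof}
One direction is Jensen's inequality. For the other, we may assume by monotone convergence that $W:=\E^xI<\infty$. Since $W^2\le\E^x\min(I,1)\cdot\E^x(I+I^2)$, it suffices to prove $\E^xI^2\lesssim W+W^2$.

Map $\bD$ conformally to the upper half-plane, with $0\mapsto i$ and $x\mapsto\infty$. Write $y,y'$ for the imaginary parts of $z,z'$. The Poisson kernel at $x$ becomes $y$, the measure $\varphi\,dm$ becomes a measure $\mu\lesssim y^{-2}dm$, and
$$\frac{yy'}{|z-\overline{z'}|^2}\lesssim g(z,z')\lesssim\frac{yy'}{|z-z'|^2},\qquad\int_{\mathbb R}g(z,s+iy')\,ds=2\min(y,y').$$
Put $\gamma(z):=g(i,z)y\gtrsim y^2/|z+i|^2$. Then $W=\int\gamma\,d\mu$, and the Markov property gives
$$\E^xI^2=2\iint g(i,z)g(z,z')y'\,d\mu(z)\,d\mu(z').$$

Where $y'\le4y$, the integrand equals $\gamma(z)g(z,z')y'/y$. Integrating first in $z'$ gives $O(W)$.

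Where $|z-z'|\ge|z'+i|/4$, the integrand is $O(\gamma(z)\gamma(z'))$, which gives $O(W^2)$.

In the remaining region, $|z+i|\ge\frac34|z'+i|$ and $3y<|z-z'|<|z+i|/3$. As $|z+i|\ge1$, it follows that $|z-i|^2=|z+i|^2-4y\gtrsim|z'+i|^2$. The integrand is therefore $O(\gamma(z')g(z,z')y/y')$, with $y<y'$. Integrating first in $z$ gives $O(W)$.
\end{proof}

Let $I_\lambda:=\int_0^\zeta v_\lambda(B_t,X)\,dt$, so that $W_\lambda(x)=\E^xI_\lambda$. By \eqref{eq:MN} and Lemma \ref{lem:conc},
\begin{equation}\label{eq:kappa}
\kappa(\lambda)\approx\E^\omega\min(I_\lambda,1).
\end{equation}
We also have
\begin{equation}\label{eq:U}
\omega(U>\lambda)+\bP^\omega(\theta_\lambda<\zeta)\lesssim\kappa(\lambda).
\end{equation}
Indeed, if $A(z)\ge\lambda$, then $A\ge\lambda/2$ on a disc of radius $c\delta(z)$ about $z$. If $z$ lies on the radius to $x$, this disc contributes at least a constant to $W_\lambda(x)$. If $z=B_{\theta_\lambda}$, then by Harnack's inequality the path stays in the disc for a time $c\delta(z)^2$ with conditional probability bounded below, and then $I_\lambda\gtrsim1$.

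\section{A two-weight inequality up to a stopping time}\label{sec:T1}
\begin{definition}[Admissible stopping time]
A stopping time $\tau\le\zeta$ is \emph{$\lambda$-admissible} for $(\sigma,\omega)$ if $A_t\le\lambda$ for $t<\tau$, and all interior stopping times $s\le t\le\tau$ satisfy
\begin{subequations}
\begin{align}
\E^\omega[(\tu_t-\tu_s)^2\,|\,\cF_s]&\le\lambda^2\rho_s,\label{eq:fw}\\
\E^\sigma[(\tw_t-\tw_s)^2\,|\,\cF_s]&\le\lambda^2\rho_s^{-1}.\label{eq:bw}
\end{align}
\end{subequations}
\end{definition}

The definition is symmetric in the two measures. Since $u^2=A^2\rho$, it implies
\begin{equation}\label{eq:h}
\E^\omega[|h_t-h_s|^2\,|\,\cF_s]\le3\lambda^2\rho_s.
\end{equation}

\begin{proposition}\label{prop:T1}
Let $\tau$ be $\lambda$-admissible, let $\Phi$ be analytic in $\bD$, and put $F:=\operatorname{Re}\Phi/u$. Then all interior stopping times $s\le t\le\tau$ satisfy
$$\E^\omega\big[|\Phi_t-\Phi_s-F_s(h_t-h_s)|^2\,\big|\,\cF_s\big]\lesssim\lambda^2\rho_s\,\E^\sigma[(F_t-F_s)^2\,|\,\cF_s].$$
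\end{proposition}

\begin{proof}
Let $\lambda=1$. All processes are considered on $[s,t]$, and $\hat F:=F-F_s$. We may replace $t$ by $s$ outside any set in $\cF_s$, so it suffices to bound the unconditional expectation by $C\E^\sigma\hat F_t^2$.

The real part of $\Phi-\Phi_s-F_s(h-h_s)$ is $\hat Fu$, and $\E^\omega\hat F_t^2u_t^2\le\E^\omega\hat F_t^2\rho_t=\E^\sigma\hat F_t^2$. Let $Y$ be the imaginary part, and let $J$ be rotation by $\pi/2$. By the Cauchy--Riemann equations,
$$dY=\hat F\,d\tu+uJ\nabla F\cdot dB.$$

First, we introduce the martingales $\mathsf N:=\E^\omega[\tu_t\,|\,\cF_\cdot]$ and $\mathsf M:=\E^\sigma[\tw_t\,|\,\cF_\cdot]$. The function $w\tu+u\tw=\operatorname{Im}(h(w+i\tw))$ is harmonic. Hence $w(\mathsf N-\tu)+u(\mathsf M-\tw)$ is a bounded $\bP$-martingale that vanishes at time $t$, and so it vanishes identically. Thus
$$\eta:=\mathsf N-\tu=\rho\,(\tw-\mathsf M).$$
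We have $\eta_t=0$, and $\eta^2\le\rho$ by \eqref{eq:fw}.

Next, we compute the differential of $Y+\hat F\eta$. Since $F$ is a $\bP^\sigma$-martingale,
$$dF=\nabla F\cdot d\hat B+\nabla F\cdot(b-a)\,dt.$$
The second formula for $\eta$, with $\nabla\rho=\rho(a-b)$ and $\rho\nabla\tw=uJb$, gives
$$d\langle F,\eta\rangle=\nabla F\cdot\big(\eta(a-b)+uJb\big)\,dt-\rho\,d\langle F,\mathsf M\rangle.$$
Insert these in $d(Y+\hat F\eta)=\hat F\,d\mathsf N+uJ\nabla F\cdot dB+\eta\,dF+d\langle F,\eta\rangle$. Because $J\nabla F\cdot b=-\nabla F\cdot Jb$, the terms containing $a$ and $b$ cancel, and
\begin{equation}\label{eq:identity}
d(Y+\hat F\eta)=\hat F\,d\mathsf N+(uJ\nabla F+\eta\nabla F)\cdot d\hat B-\rho\,d\langle F,\mathsf M\rangle.
\end{equation}

Finally, we estimate the integrals of these three terms in $L^2(\bP^\omega)$; their sum is $Y_t$. For the first, \eqref{eq:fw}, \eqref{eq:carleson} and Doob's inequality give
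$$\E^\omega\int\hat F^2d\langle\mathsf N\rangle\le\E^\sigma\sup\hat F^2\le4\E^\sigma\hat F_t^2.$$
For the second, \eqref{eq:transfer} gives
$$\E^\omega\int(u^2+\eta^2)\,d\langle F\rangle\le2\E^\omega\int\rho\,d\langle F\rangle=2\E^\sigma\hat F_t^2.$$
For the third, let $D:=\int_s^\cdot\rho\,|d\langle F,\mathsf M\rangle|$. It is square integrable because $\rho,F,\mathsf M$ are bounded. By \eqref{eq:transfer} and the Kunita--Watanabe inequality,
$$\E^\omega D_t^2=2\E^\sigma\int D\,|d\langle F,\mathsf M\rangle|\le2\Big(\E^\sigma\int D^2d\langle\mathsf M\rangle\Big)^{1/2}\big(\E^\sigma\hat F_t^2\big)^{1/2}.$$
By \eqref{eq:bw} and \eqref{eq:carleson} with the measures interchanged, $\E^\sigma\int D^2d\langle\mathsf M\rangle\le\E^\omega D_t^2$. Hence $\E^\omega D_t^2\le4\E^\sigma\hat F_t^2$.
\end{proof}

The next two lemmas pass between admissible times and good sets.

\begin{lemma}\label{lem:toset}
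Let $\tau$ be $\lambda$-admissible, let $0<\epsilon\le\frac12$, and put $G:=\{x:\bP^x(\tau<\zeta)\le\epsilon\}$. Then $G$ is $C\lambda$-good, and $\omega(\bT\setminus G)\le\epsilon^{-1}\bP^\omega(\tau<\zeta)$.

If $\epsilon$ is small enough, depending only on a given aperture, then the nontangential maximal function of $H(f\sigma)$ maps $L^2(\sigma)$ into $L^{2,\infty}(\omega|_G)$.
\end{lemma}

\begin{proof}
The measure estimate is Chebyshev's inequality. We may assume that $\tau>0$ and that $f$ is real. Let
\begin{equation}\label{eq:Phi}
\Phi(z):=\int\frac{\xi+z}{\xi-z}f(\xi)\,d\sigma(\xi).
\end{equation}
Then $2H(f\sigma)=\Phi+\Phi_0$, $\Phi_0=F_0u_0$, and $F_t=\E^\sigma[f(X)\,|\,\cF_t]$. Proposition \ref{prop:T1} with $s=0$, estimate \eqref{eq:h}, and $A_0\le\lambda$ give
\begin{equation}\label{eq:stopped}
\E^\omega|H(f\sigma)(B_t)|^2\lesssim\lambda^2\norm{f}^2_{L^2(\sigma)}\quad\text{for every interior }t\le\tau.
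\end{equation}
For a trigonometric polynomial $f$, take $t=\tau\wedge\zeta_n$. By Lemma \ref{lem:limit}(i) and Fatou's lemma, $\int|H(f\sigma)(x)|^2\,\bP^x(\tau=\zeta)\,d\omega(x)\lesssim\lambda^2\norm{f}^2_{L^2(\sigma)}$. Thus $G$ is $C\lambda$-good.

For general $f$, applying \eqref{eq:stopped} at first passage times gives
$$\bP^\omega\Big(\sup_{t<\tau}|H(f\sigma)(B_t)|>y\Big)\lesssim\lambda^2y^{-2}\norm{f}^2_{L^2(\sigma)}.$$
Now we use the argument of Burkholder, Gundy and Silverstein \cite{BGS}. If $z$ lies in a Stolz angle at $x$, then the path makes a closed loop around $z$ with $\bP^x$-probability at least some $c_0>0$ depending only on the aperture. On that loop, the maximum of $|H(f\sigma)|$ is at least its value at $z$. Taking $\epsilon\le c_0/2$ proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:totime}
Let $G$ be $\lambda$-good, and let $\tau_G$ be the first time that $P(\omega|_G)\le w/2$. Then $\tau_G$ is $C\lambda$-admissible, and $\bP^\omega(\tau_G<\zeta)\le2\omega(\bT\setminus G)$.
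\end{lemma}

\begin{proof}
The last estimate is \eqref{eq:half}. Let $\nu:=\omega|_G$. We may assume that $\tau_G>0$, so that $P\nu\le w\le2P\nu$ up to time $\tau_G$.

By Lemma \ref{lem:RK}, $\E^\nu[(\tu(X)-\tu_t)^2\,|\,\cF_t]\le4\lambda^2(u/P\nu)_t$ for every interior $t$. Using this at both $s$ and $t$ gives \eqref{eq:fw} for the pair $(\sigma,\nu)$, with $4\lambda$ in place of $\lambda$. The same argument with $\psi$ gives \eqref{eq:bw}. Since also $uP\nu\le4\lambda^2$, the time $\zeta$ is $4\lambda$-admissible for $(\sigma,\nu)$.

The bound on $A$ and estimate \eqref{eq:fw} pass to $(\sigma,\omega)$ up to time $\tau_G$, by \eqref{eq:doob}. For \eqref{eq:bw}, apply Proposition \ref{prop:T1} to the pair $(\nu,\sigma)$ and to $\Phi=w+i\tw$. Here $F=w/P\nu$ takes values in $[1,2]$, so
$$\E^\sigma\big[\big(\tw_t-\tw_s-F_s((\tw_\nu)_t-(\tw_\nu)_s)\big)^2\,\big|\,\cF_s\big]\lesssim\lambda^2\rho_s^{-1}.$$
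Combining this with \eqref{eq:bw} for $(\sigma,\nu)$ proves the lemma.
\end{proof}

\section{Size of the good sets}\label{sec:piece}
\subsection{Sufficiency}
Theorem \ref{thm:piece}(i) follows from Lemma \ref{lem:toset} and the next proposition.

\begin{proposition}\label{prop:suff}
There is a $C\lambda$-admissible stopping time $\tau$ with $\bP^\omega(\tau<\zeta)\lesssim\kappa(\lambda)$.
\end{proposition}

\begin{proof}
Let $\lambda=1$. Up to time $\theta_1$, the process $M_t$ is a local $\bP^\sigma$-martingale and $N_t$ is a local $\bP^\omega$-martingale. For $t\le\theta_1$, put
$$L_t:=\int_0^t\rho|\nabla M|^2\,ds,\qquad K_t:=\int_0^t\rho^{-1}|\nabla N|^2\,ds.$$
By \eqref{eq:transfer}, all interior $s\le t\le\theta_1$ satisfy
\begin{subequations}
\begin{align}
\E^\sigma[(M_t-M_s)^2\,|\,\cF_s]&=\rho_s^{-1}\,\E^\omega[L_t-L_s\,|\,\cF_s],\label{eq:L}\\
\E^\omega[(N_t-N_s)^2\,|\,\cF_s]&=\rho_s\,\E^\sigma[K_t-K_s\,|\,\cF_s].\label{eq:K}
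\end{align}
\end{subequations}

Let $\cG:=\{\theta_1=\zeta,\ U(X)\le1,\ I_1<1\}$, and let $\tau$ be the first time that $\bP^\omega(\cG\,|\,\cF_t)\le\frac12$. By \eqref{eq:half}, \eqref{eq:kappa} and \eqref{eq:U}, we have $\bP^\omega(\tau<\zeta)\lesssim\kappa(1)$. We may assume that $\tau>0$.

The conditional probability of $\cG$ vanishes once $A$ or $L$ reaches $1$. Hence $\tau\le\theta_1$ and $L_\tau\le1$. Now \eqref{eq:L} and \eqref{eq:MN} give \eqref{eq:bw} with an absolute constant.

It remains to prove \eqref{eq:fw}. First, we note that
\begin{equation}\label{eq:offE}
\int_{\bT\setminus E(z)}|h-h(z)|^2P_z\,d\omega_1\le u(z).
\end{equation}
This follows from the definition of $E(z)$ by monotone convergence, on letting $|h(x)-h(z)|$ increase to its supremum over $x\in\{U\le1\}\setminus E(z)$.

Next, fix an interior $s\le\tau$. For $0\le\ell\le2$, let $s_\ell$ be the first time after $s$ at which $K-K_s=\ell$, or $\theta_1$ if there is none. By \eqref{eq:K}, \eqref{eq:MN}, Lemma \ref{lem:limit}(i) and Fatou's lemma,
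\begin{equation}\label{eq:block}
\E^\omega[(\tu_{s_\ell}-\tu_s)^2\,|\,\cF_s]\lesssim\rho_s.
\end{equation}
On $\cG$, the set of $\ell$ with $s_\ell<\zeta$ and $X\in E(B_{s_\ell})$ has length at most
$$\int_s^\zeta1_{E(B_t)}(X)\,dK_t\le I_1<1.$$
Integrating over the remaining $\ell\in[0,2]$, we obtain
$$1_\cG\,(\tu(X)-\tu_s)^2\le2\int_0^2\Big((\tu_{s_\ell}-\tu_s)^2+|h(X)-h_{s_\ell}|^2\,1_{\{s_\ell<\zeta,\ U(X)\le1,\ X\notin E(B_{s_\ell})\}}\Big)\,d\ell.$$
By \eqref{eq:offE}, the second term has conditional expectation at most $\rho_{s_\ell}1_{\{s_\ell<\zeta\}}$ given $\cF_{s_\ell}$. Together with \eqref{eq:block}, this gives
\begin{equation}\label{eq:onG}
\E^\omega[(\tu(X)-\tu_s)^2;\,\cG\,|\,\cF_s]\lesssim\rho_s.
\end{equation}

Finally, let $s\le t\le\tau$ be interior. Since $\bP^\omega(\cG\,|\,\cF_t)\ge\frac12$,
$$(\tu_t-\tu_s)^2\le4\,\E^\omega[(\tu(X)-\tu_s)^2+(\tu(X)-\tu_t)^2;\,\cG\,|\,\cF_t].$$
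Applying \eqref{eq:onG} at $s$ and at $t$ proves \eqref{eq:fw} with an absolute constant.
\end{proof}

\subsection{Necessity}
We prove Theorem \ref{thm:piece}(ii) with $\lambda=1$. Put $R:=\int_0^1\sqrt{\fn(t)}\,dt$. This is positive, by Lemma \ref{lem:RK}(i) at $z=0$.

For each integer $k\le0$, choose a $2^k$-good set whose complement has measure at most $\fn(2^k)+R^2$. Let $G_k$ be the union of the chosen sets with indices at most $k$; it is $2^{k+1}$-good. By Lemma \ref{lem:totime}, the times $\tau_k:=\tau_{G_k}$ are $C2^k$-admissible. They increase with $k$, and they vanish when $C2^k<A(0)$. The numbers $p_k:=\bP^\omega(\tau_k<\zeta)$ satisfy
\begin{equation}\label{eq:pk}
\sum_{k\le0}2^k\sqrt{p_k}\lesssim R.
\end{equation}
Fix an absolute $k_0$ such that $\tau:=\tau_{k_0}$ is $\frac14$-admissible. Then $p_{k_0}\lesssim R^2$. The first term of $v_1$ vanishes before $\tau$, so \eqref{eq:kappa} gives
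\begin{equation}\label{eq:split}
\kappa(1)\lesssim p_{k_0}+\E^\omega L_\tau+\E^\omega\int_0^\tau1_{E(B_s)}(X)\,dK_s.
\end{equation}

First, we estimate the term with $L$. Put $t_k:=\tau_k\wedge\zeta_n$. By \eqref{eq:bw},
$$\E^\sigma(\tw_{t_k}-\tw_{t_{k-1}})^2\lesssim4^k\,\E^\sigma[\rho^{-1}_{t_{k-1}};\,\tau_{k-1}<\zeta_n]\le4^kp_{k-1}.$$
Hence $\norm{\tw_{t_{k_0}}}_{L^2(\bP^\sigma)}\lesssim R$, by \eqref{eq:pk}. Also $\bP^\omega(\theta_\ell<\zeta)\le p_k$ whenever $\ell>C2^k$, so \eqref{eq:beta} gives $\norm{(\beta/u)_{t_{k_0}}}_{L^2(\bP^\sigma)}\lesssim R$. By \eqref{eq:L},
$$\E^\omega L_\tau\le\sup_n\E^\sigma M_{\tau\wedge\zeta_n}^2\lesssim R^2.$$

Next, we estimate the term with $K$. Fix a time $s$ and work on $\{s<\tau\}$. Put $z:=B_s$ and
$$e_s:=\E^\omega\big[\sqrt{\rho_\tau/\rho_s};\,\tau<\zeta\,\big|\,\cF_s\big].$$
For $y>0$, we have
$$\min(|h(X)-h_s|,y)^2\le2|h_\tau-h_s|^2+2y\,|h(X)-h_\tau|\,1_{\{\tau<\zeta\}}.$$
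Take the conditional expectation over $\{U(X)\le1\}$. We use \eqref{eq:h} and Fatou's lemma for the first term, and Lemma \ref{lem:limit}(ii) at $B_\tau$ for the second. This gives
$$\frac1{w(z)}\int\min(|h-h(z)|,y)^2P_z\,d\omega_1\le\frac38\rho_s+Cy\sqrt{\rho_s}\,e_s.$$
Choose $y:=\sqrt{\rho_s}/(2Ce_s)$, or let $y\to\infty$ if $e_s=0$. The integral is then at most $u(z)$. Therefore every $x\in E(z)$ satisfies $|h(x)-h(z)|>y$, and Chebyshev's inequality yields
\begin{equation}\label{eq:cost}
\bP^\omega(X\in E(B_s)\,|\,\cF_s)\le\rho_s/y^2\lesssim e_s^2.
\end{equation}

By \eqref{eq:K}, \eqref{eq:MN} and \eqref{eq:fw}, we have $\E^\sigma[K_\tau-K_t\,|\,\cF_t]\lesssim1$ for every interior $t\le\tau$. Since $(K_\tau-K_s)^2=2\int_s^\tau(K_\tau-K_t)\,dK_t$, also $\E^\sigma[(1+K_\tau-K_s)^2\,|\,\cF_s]\lesssim1$. The Cauchy--Schwarz inequality and \eqref{eq:doob} now give
$$e_s^2\lesssim\E^\omega[(1+K_\tau-K_s)^{-2};\,\tau<\zeta\,|\,\cF_s].$$
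Inserting this in \eqref{eq:cost} and integrating in $s$, we conclude that
$$\E^\omega\int_0^\tau1_{E(B_s)}(X)\,dK_s\lesssim\E^\omega\Big[\int_0^\tau\frac{dK_s}{(1+K_\tau-K_s)^2};\,\tau<\zeta\Big]\le p_{k_0}.$$
All three terms in \eqref{eq:split} are thus $O(R^2)$, and Theorem \ref{thm:piece} is proved. \qed

\section{Norm inequalities and boundary values}\label{sec:norm}
\subsection{Almost everywhere convergence}
\begin{proof}[Proof of Theorem \ref{thm:ae}]
Assertion (ii) says that $\kappa(\lambda)\to0$.

If (i) holds, then the boundary value operator is continuous from $L^2(\sigma)$ to $L^0(\omega)$, by the Banach--Steinhaus theorem. Lemma \ref{lem:fact}(iii) gives $\fn(\lambda)\to0$, and Theorem \ref{thm:piece}(ii) gives $\kappa(\lambda)\to0$.

Conversely, assume (ii) and fix an aperture. By Proposition \ref{prop:suff} and Lemma \ref{lem:toset}, outside a set of arbitrarily small measure the maximal operator is of weak type $(2,2)$, and the limits exist for trigonometric polynomials. By density, they exist almost everywhere on that set for every $f\in L^2(\sigma)$.
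\end{proof}

This proof also shows that the boundary values depend continuously on $f$ in measure. Hence, by Fatou's lemma, the inequalities below extend from trigonometric polynomials to $L^2(\sigma)$.

\begin{proof}[Proof of Corollary \ref{cor:model}]
By Clark's theorem \cite{C}, the map $f\mapsto(1-\bar\alpha\Theta)H(f\sigma_\alpha)$ is unitary from $L^2(\sigma_\alpha)$ onto $K_\Theta$. If all functions in $K_\Theta$ have limits $\omega$-a.e., then so does $\Theta$, because $\Theta/z\in K_\Theta$. The same is true if all $H(f\sigma_\alpha)$ have limits, because $H\sigma_\alpha=1/(1-\bar\alpha\Theta)$. In either case the factor $1-\bar\alpha\Theta$ has a nonzero limit $\omega$-a.e. The two properties are therefore equivalent, and Theorem \ref{thm:ae} applies.
\end{proof}

\subsection{The weak-type inequality}
Since $q<1$, we have $r<2$. Theorem \ref{thm:piece} and Hardy's inequality then give
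\begin{equation}\label{eq:equiv}
\sup_\lambda\lambda^r\kappa(\lambda)\approx\sup_\lambda\lambda^r\fn(\lambda),\qquad\int_0^\infty\kappa(\lambda)\lambda^{r-1}d\lambda\approx\int_0^\infty\fn(\lambda)\lambda^{r-1}d\lambda.
\end{equation}
Theorem \ref{thm:norm}(i) now follows from Lemma \ref{lem:fact}(ii).

\subsection{The strong-type inequality}
The necessity in Theorem \ref{thm:norm}(ii) follows from Khintchine's inequality, Lemma \ref{lem:fact}(i) and \eqref{eq:equiv}. For the sufficiency, we scale the measures so that $\omega(\bT)=1$ and the right-hand side equals $1$.

First, we choose stopping times. Apply Theorem \ref{thm:maurey} to the functions $H(k_z\sigma)/\sqrt{u(z)}$, and put $\nu:=\phi\omega$. By \eqref{eq:equiv}, there are increasing $C2^k$-good sets $G_k\subseteq\{\phi\ge4^{-k}\}$, $k\ge0$, with $\sum_k2^{kr}\omega(\bT\setminus G_k)\lesssim1$. Let $\tau_k:=\tau_{G_k}$, $\tau_{-1}:=0$, and $p_k:=\bP^\omega(\tau_k<\zeta)$. By Lemma \ref{lem:totime}, $\tau_k$ is $C2^k$-admissible, and
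\begin{equation}\label{eq:sum}
\sum_{k\ge0}2^{kr}p_{k-1}\lesssim1.
\end{equation}
If $\tau_k>0$, then
\begin{equation}\label{eq:compare}
w\le2\cdot4^kP\nu\quad\text{up to time }\tau_k.
\end{equation}

Next, let $Q:=P(h\nu)/P\nu$ and $\varepsilon:=h-Q$. By Lemma \ref{lem:RK}(i),
\begin{equation}\label{eq:Qe}
|\varepsilon|^2\le\frac{4u}{P\nu},\qquad\E^\nu[|Q_t-Q_s|^2\,|\,\cF_s]\le4\Big(\frac u{P\nu}\Big)_s.
\end{equation}
Let $f$ be a real trigonometric polynomial with $\norm{f}_{L^2(\sigma)}=1$. Define $\Phi$ by \eqref{eq:Phi}, and put $F:=\operatorname{Re}\Phi/u$ and $Z:=\Phi-F\varepsilon$. Write $t_k:=\tau_k\wedge\zeta_n$, and let $\Delta_k$ denote the increment from $t_{k-1}$ to $t_k$. Then
$$\Delta_kZ=(\Delta_k\Phi-F_{t_{k-1}}\Delta_kh)-\varepsilon_{t_k}\Delta_kF+F_{t_{k-1}}\Delta_kQ.$$
Proposition \ref{prop:T1}, together with \eqref{eq:compare} and \eqref{eq:Qe}, gives $\E^\omega|\Delta_kZ|^2\lesssim4^kd_k$, where
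$$d_k:=\E^\sigma|\Delta_kF|^2+\E^\nu|F_{t_{k-1}}\Delta_kQ|^2.$$
The first terms sum to at most $1$, by orthogonality. By \eqref{eq:Qe} and \eqref{eq:carleson} for the pair $(\sigma,\nu)$, the second terms sum to at most $4\E^\sigma\sup_tF_t^2\le16$. Since $\Delta_kZ=0$ unless $\tau_{k-1}<\zeta$, H\"older's inequality and \eqref{eq:sum} give
$$\E^\omega|Z_{t_l}-Z_0|^q\lesssim\sum_{k=0}^l(4^kd_k)^{q/2}p_{k-1}^{1-q/2}\le\Big(\sum_kd_k\Big)^{q/2}\Big(\sum_k2^{kr}p_{k-1}\Big)^{1-q/2}\lesssim1,$$
uniformly in $l$ and $n$.

Finally, we pass to the boundary. Jensen's inequality gives $\nu(\bT)\gtrsim1$, so $u_0\lesssim1$ by Lemma \ref{lem:RK}(i). Hence $|Z_0|+|\Phi_0|\lesssim|F_0|\sqrt{u_0}\le1$.

On $\{\tau_l=\zeta\}$, both $h_{t_l}$ and $Q_{t_l}$ tend to $h(X)$ as $n\to\infty$, by Lemma \ref{lem:limit}(i) and martingale convergence. Since $F$ is bounded, $Z_{t_l}\to\Phi(X)$ there. Letting $n\to\infty$ and then $l\to\infty$, Fatou's lemma yields
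$$\int|2H(f\sigma)|^q\,d\omega=\E^\omega|\Phi(X)+\Phi_0|^q\lesssim1.$$
This completes the proof of Theorem \ref{thm:norm}. \qed

\end{document}
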